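\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}[section]

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{Linear copies of $L_p$ from coarse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that for $2<p<\infty$, a subspace of $L_p$ into which $L_p$ embeds coarsely or uniformly contains a linear copy of $L_p$. We also locate the threshold for this rigidity among subspaces of $L_q$, $q\geqslant p$. If $p>4-4/q$, then $L_p$ coarsely embeds into a subspace of $L_q$ exactly when that subspace contains $L_q$ linearly, and if $p<4-4/q$, this is false. Finally, we obtain uncountably many complemented subspaces of $L_p$, no two of which coarsely embed into each other.
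\end{abstract}

\maketitle

\section{Introduction}

A separable Banach space which admits a bi-Lipschitz embedding into a reflexive space is isomorphic to a subspace of it, as one sees by differentiating (see \cite{BL}). If the embedding is bi-Lipschitz only for large distances, Ribe's theorem \cite{Ribe1} recovers the finite dimensional subspaces, but in general not the space itself \cite{Ribe2}. Coarse and uniform embeddings, whose moduli are arbitrary, retain much less. For example, if $1\leqslant p\leqslant 2$, then $L_p$ embeds in both senses into $\ell_2$ \cite{AMM,Nowak}. For $p>2$, Mendel and Naor \cite{MN1,MN2} showed that $L_p$ embeds coarsely or uniformly into $L_q$ if and only if $p\leqslant q$. Their obstruction is local. Since every infinite dimensional, non-Hilbertian subspace of $L_p$ contains $\ell_p$, no local invariant can tell which of these subspaces coarsely contain $L_p$.

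Asymptotic invariants see more. Kalton and Randrianarivony \cite{KR} proved a concentration inequality for Lipschitz maps from Hamming graphs into reflexive, asymptotically uniformly smooth spaces, and showed that $L_p$ has no coarse Lipschitz embedding into $\ell_p\oplus \ell_2$. Lancien and Raja \cite{LR} extended the inequality to quasi-reflexive spaces, and Causey \cite{Causey} weakened its hypothesis to asymptotic equal norm type. Except at the $c_0$ end of the scale \cite{BLS}, these inequalities only limit the growth of the compression modulus, and do not exclude coarse embeddings. Moreover, Bourgain, Rosenthal, and Schechtman \cite{BRS} found a transfinite hierarchy of subspaces of $L_p$ which do not contain $L_p$, and the classes of \cite{Causey} do not separate its higher members from $L_p$. One is led to ask into which subspaces of $L_p$ the space $L_p$ coarsely embeds. The question was raised already for the subspace $\ell_p$ (see \cite{Baudier}, and \cite{Sw} for equivariant embeddings). We answer it for every subspace.

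\begin{theorem}\label{main} Let $2<p<\infty$ and let $X$ be a subspace of $L_p$. The following are equivalent.
\begin{enumerate}[(i)]
\item $L_p$ coarsely embeds into $X$.
\item $L_p$ uniformly embeds into $X$.
\item $L_p$ is linearly isomorphic to a subspace of $X$.
\end{enumerate}
\end{theorem}

The rigidity persists when the exponent of the target is increased, but only up to a threshold. Below, $\rho_f$ and $\omega_f$ are the compression and expansion moduli of $f$.

\begin{theorem}\label{threshold} Let $2<p\leqslant q<\infty$.
\begin{enumerate}[(i)]
\item Suppose $p>4-4/q$. There is a constant $C=C(p,q)$ such that if $X$ is a subspace of $L_q$ containing no isomorph of $L_q$, then every map $f:L_p\to X$ satisfies
$$\sup_{t>0}\rho_f(t)\leqslant C\inf_{t>0}\omega_f(t).$$
Thus $L_p$ embeds coarsely, or uniformly, into a subspace of $L_q$ if and only if that subspace contains an isomorph of $L_q$.
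\item Suppose $p<4-4/q$. Then $L_p$ coarsely embeds into a subspace of $L_q$ which contains no isomorph of $L_q$.
\end{enumerate}
\end{theorem}

Since $(p-2)^2>0$, the hypothesis of $(i)$ holds when $q=p$, which gives Theorem \ref{main}. It also holds for every $q\geqslant p$ when $p\geqslant 4$. We do not settle the boundary case $p=4-4/q$. As an application, we show that the hierarchy of \cite{BRS} does not collapse in the coarse or uniform category.

\begin{theorem}\label{app} Let $2<p<\infty$.
\begin{enumerate}[(i)]
\item If $L_p$ embeds coarsely or uniformly into a complemented subspace $X$ of $L_p$, then $X$ is isomorphic to $L_p$.
\item There are complemented subspaces $X_\alpha$, $\alpha<\omega_1$, of $L_p$ such that for $\alpha<\beta$, $X_\beta$ embeds neither coarsely nor uniformly into $X_\alpha$.
\end{enumerate}
\end{theorem}

For Theorem \ref{threshold}$(i)$, we evaluate $f$ on a sum of $k$ random sign functions, each living at its own dyadic level. The law of this vector is unchanged when its signs are resampled on any given clopen set $A$, provided the levels are fine enough. As the levels tend to infinity, the influence of $A$ on $f$ produces a measure $\nu(A)$ with values in $L_{q/2}$. We show that $\nu$ is not diffuse, and from this we build a Haar system in $X$.

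Several ingredients have precedents. The comparison of small and large moves after smoothing comes from metric cotype \cite{MN2}, and the use of Rosenthal's inequality on random subsets from the metric $X_p$ inequalities \cite{NS}. The $k$-tuples of levels form a Hamming graph, on which we take iterated weak limits as in \cite{KR,LR,Causey}. Section \ref{cone} uses the distinction between atomic and diffuse operators from \cite{Kalton1}, together with limiting square functions as in \cite{JMST,HOS}. Theorem \ref{threshold}$(ii)$ uses a variant of the snowflake embedding of \cite{MN1}, partitions of unity built from the tails of a vector in the spirit of \cite{Kalton2}, and the gluing of annuli from \cite{Ribe2}.

\section{Definitions}

\subsection{Embeddings and martingales}

All Banach spaces are real and all subspaces are closed. For a map $f$ between subsets of Banach spaces, let
$$\omega_f(t)=\sup\{\|f(x)-f(y)\|:\|x-y\|\leqslant t\},\qquad \rho_f(t)=\inf\{\|f(x)-f(y)\|:\|x-y\|\geqslant t\}.$$
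We say $f$ is a \emph{coarse embedding} if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as $t\to\infty$. We say $f$ is a \emph{uniform embedding} if $\rho_f>0$ and $\omega_f(t)\to0$ as $t\to0$. The symbols $\lesssim$ and $\approx$ denote inequality and equivalence up to constants which depend only on the exponents involved.

Let $\Delta=\{0,1\}^\nn$, with its Haar measure $|\cdot|$, and let $L_p=L_p(\Delta)$. Let $\D_m$ be the partition of $\Delta$ into the $2^m$ cylinders determined by the first $m$ digits, let $\D=\cup_m\D_m$, and let $P_m$ be the conditional expectation with respect to $\D_m$. Recall that $L_p(\ell_2)$ is isometric to a subspace of $L_p$. For a Hilbert space valued function $z$, we write $|z|$ for its pointwise norm.

\begin{fact}[see \cite{Burkholder,Stein}]\label{mart} Let $(Q_l)$ be the conditional expectations of a filtration and let $1<r<\infty$.
\begin{enumerate}[(i)]
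\item Hilbert space valued martingale differences satisfy $\|\sum d_l\|_r\approx\|(\sum|d_l|^2)^{1/2}\|_r$.
\item For any functions $u_l$, $\|(\sum|Q_lu_l|^2)^{1/2}\|_r\lesssim\|(\sum|u_l|^2)^{1/2}\|_r$.
\item If $u_l\geqslant0$, then $\|\sum Q_{l-1}u_l\|_r\lesssim\|\sum u_l\|_r$. If also $Q_lu_l=u_l$, then
$$\Bigl\|\sum u_l\Bigr\|_r^r\approx\Bigl\|\sum Q_{l-1}u_l\Bigr\|_r^r+\sum\|u_l\|_r^r.$$
\end{enumerate}
\end{fact}

For independent variables, $(i)$ and $(iii)$ give Rosenthal's inequalities.

\subsection{The cube}

Let $\Lambda$ be countable and let $\Sigma=\{-1,1\}^\Lambda$ carry the uniform probability. All functions on $\Sigma$ will depend on finitely many coordinates, so each has a finite Walsh expansion $h(\ee)=\sum_S\widehat h(S)\prod_{a\in S}\ee_a$. For $\Gamma\subset\Lambda$, let $E_\Gamma$ average over the coordinates in $\Gamma$, and let $D_\Gamma=1-E_\Gamma$. Let $\mathcal N=\sum_{a\in\Lambda}D_{\{a\}}$ and $T_t=e^{-t\mathcal N}$. Thus $T_t$ multiplies $\widehat h(S)$ by $e^{-t|S|}$. Equivalently, $T_th(\ee)=\E h(\ee')$, where $\ee'$ is obtained by reversing each sign independently with probability $(1-e^{-t})/2$. All of these operators commute.

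\begin{fact}\label{classical} Let $2<q<\infty$.
\begin{enumerate}[(i)]
\item \cite{Bonami} If $1+(q-1)e^{-2t}\leqslant q_1$, then $\|T_th\|_q\leqslant\|h\|_{q_1}$.
\item \cite{Stein} Every symmetric Markov semigroup $e^{-t\mathcal L}$ satisfies $\|\mathcal Le^{-t\mathcal L}h\|_q\lesssim t^{-1}\|h\|_q$.
\item \cite{LO} If $1<a\leqslant2$, $h\geqslant0$ is a function on a finite product of probability spaces, and $\E_i$ averages over the $i^{th}$ factor, then
$$\E h^a-(\E h)^a\leqslant\sum_i\E\bigl[\E_ih^a-(\E_ih)^a\bigr].$$
\end{enumerate}
\end{fact}

\section{Discussion of the inequalities}

From now on, $2<q<\infty$. The first lemma is stated for scalar functions. By Fubini's theorem, it holds for $L_q$-valued functions as well.

\begin{lemma}\label{cube} Let $\Gamma_1,\ldots,\Gamma_M\subset\Lambda$ be disjoint, with union $\Gamma$, and write $D_j=D_{\Gamma_j}$. For any $h$ and $t>0$,
\begin{enumerate}[(i)]
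\item $\sum_j\|D_jT_th\|_q^q\lesssim t^{-1}\|h\|_q^q$,
\item $\|(\sum_j|D_jT_th|^2)^{1/2}\|_q\lesssim t^{-1}\|h\|_q$,
\item $\|D_\Gamma h\|_q\lesssim\|(\sum_j|D_jh|^2)^{1/2}\|_q$.
\end{enumerate}
\end{lemma}

\begin{proof} $(i)$ We have $\sum_j\|D_jT_th\|_2^2\leqslant\sum_S|S|e^{-2t|S|}\widehat h(S)^2\leqslant t^{-1}\|h\|_2^2$ and $\max_j\|D_jT_th\|_\infty\leqslant2\|h\|_\infty$. Now apply the Riesz--Thorin theorem.

$(ii)$ By Khintchine's inequality, it suffices to prove $\|\mathcal LT_th\|_q\lesssim t^{-1}\|h\|_q$ whenever $\mathcal L$ is the sum of some of the $D_j$. We use the Stroock--Varopoulos comparison. Write $u^{[a]}=\operatorname{sgn}(u)|u|^a$, and note that for real $u,v$,
$$(u-v)(u^{[q-1]}-v^{[q-1]})\approx(u^{[q/2]}-v^{[q/2]})^2.$$
If $\ee'$ is obtained from $\ee$ by resampling the coordinates in a set $\Gamma'$, then $\E[gD_{\Gamma'}h]=\frac12\E(g(\ee)-g(\ee'))(h(\ee)-h(\ee'))$. Since $\mathcal L\leqslant\mathcal N$ on $L_2$, it follows that
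$$\E[h^{[q-1]}\mathcal Lh]\approx\E[h^{[q/2]}\mathcal Lh^{[q/2]}]\leqslant\E[h^{[q/2]}\mathcal Nh^{[q/2]}]\approx\E[h^{[q-1]}\mathcal Nh].$$
So there is $c=c(q)>0$ such that $\E[h^{[q-1]}(\mathcal N-c\mathcal L)h]\geqslant0$ for all $h$. Differentiating in $t$, we see that $\|e^{-t(\mathcal N-c\mathcal L)}h\|_q^q$ is non-increasing. We conclude by writing $\mathcal LT_t=\mathcal Le^{-ct\mathcal L}e^{-t(\mathcal N-c\mathcal L)}$ and applying Fact \ref{classical}$(ii)$.

$(iii)$ With $Q_j=\prod_{l>j}E_{\Gamma_l}$, $D_\Gamma h$ is the sum of the martingale differences $Q_jD_jh$. Apply Fact \ref{mart}$(i)$ and $(ii)$.
\end{proof}

The next lemma, a variant of the moment inequalities of \cite{BBLM}, is our substitute for concentration on Hamming graphs. It is essential that the constant in front of the sum does not depend on $k$, and that neither constant depends on the factors.

\begin{lemma}\label{hamming} For each $k\in\nn$ there is $C_k=C_k(q)$ such that every $\psi\geqslant0$ on a product of $k$ finite probability spaces satisfies
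$$\E\psi^q\leqslant2^{q+2}\sum_{i=1}^k\E|\psi-\E_i\psi|^q+C_k(\E\psi^2)^{q/2}.$$
\end{lemma}

\begin{proof} Fix $1<a<\min\{2,q/2\}$ so close to $1$ that $u^a-1-a(u-1)\leqslant1/2k$ for $0\leqslant u\leqslant2^q$. Let $h=\psi^{q/a}$, fix $i$, and let $b=(\E_i\psi)^{q/a}$. By convexity,
$$\E_ih^a-(\E_ih)^a\leqslant\E_i\bigl[h^a-b^a-ab^{a-1}(h-b)\bigr].$$
Where $\psi\leqslant2\E_i\psi$, the integrand on the right is at most $b^a/2k\leqslant\E_i\psi^q/2k$. Elsewhere it is at most $h^a=\psi^q\leqslant2^q|\psi-\E_i\psi|^q$. Fact \ref{classical}$(iii)$ now gives
$$\tfrac12\E\psi^q\leqslant\|\psi\|_{q/a}^q+2^q\sum_i\E|\psi-\E_i\psi|^q.$$
Since $2<q/a<q$, the inequalities of H\"older and Young give $\|\psi\|_{q/a}^q\leqslant\frac14\|\psi\|_q^q+\frac14C_k\|\psi\|_2^q$ for a suitable $C_k$.
\end{proof}

\section{The cone $\mathfrak C(X)$}\label{cone}

Let $X$ be a subspace of $L_q$ and let $r=q/2$. For $d\in\nn$, let $X_d=X\cap\ker P_d$, and let $\mathfrak C_d(X)$ be the norm closure in $L_r$ of the set of finite sums $\sum z_j^2$ with $z_j\in X_d$. Each $\mathfrak C_d(X)$ is a closed convex cone, hence weakly closed. We define $\mathfrak C(X)=\cap_d\mathfrak C_d(X)$.

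\begin{proposition}\label{squares} If $(u_l)_{l=1}^\infty\subset\mathfrak C(X)$ and $\inf_l\|u_l\|_r>0$, then there is $(z_l)_{l=1}^\infty\subset X$ such that $\|\sum a_lz_l\|_q\approx\|\sum a_l^2u_l\|_r^{1/2}$ for all $(a_l)\in c_{00}$.
\end{proposition}

\begin{proof} Fix $u\in\mathfrak C(X)$, $d_0\in\nn$, and $0<\eta<1$. We claim that there are $d_0<\ldots<d_M$, functions $y_t$ in the range of $P_{d_t}-P_{d_{t-1}}$, and $z\in X$ such that
$$\Bigl\|z-\sum_{t=1}^My_t\Bigr\|_q<\eta,\qquad\Bigl\|u-\sum_{t=1}^My_t^2\Bigr\|_r<2\eta.$$
Let $M$ be large. Given $d_{t-1}$, choose finitely many $w_{t,j}\in X_{d_{t-1}}$ and then $d_t$ so that
$$\Bigl\|u-\sum_j(P_{d_t}w_{t,j})^2\Bigr\|_r<\eta,\qquad\sum_j\|w_{t,j}-P_{d_t}w_{t,j}\|_q<\eta/M.$$
Let $Y_t=\sum_j\ee_{t,j}P_{d_t}w_{t,j}$, with independent random signs. Then $\|u-\E Y_t^2\|_r<\eta$, and by Khintchine's inequality, $\E\|Y_t^2\|_r^r\lesssim(\|u\|_r+1)^r$. Since $L_r$ has type $r_0=\min\{r,2\}>1$,
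$$\E\Bigl\|\frac1M\sum_t(Y_t^2-\E Y_t^2)\Bigr\|_r\lesssim M^{1/r_0-1}(\|u\|_r+1).$$
If $M$ was large enough, the claim holds with $y_t=M^{-1/2}Y_t$ and $z=M^{-1/2}\sum_{t,j}\ee_{t,j}w_{t,j}$ for some choice of signs.

Apply the claim successively to $u_1,u_2,\ldots$, with errors $\eta_l$, starting each time from the last level used. The resulting $y_{l,t}$ form a martingale difference sequence, so
$$\Bigl\|\sum_la_l\sum_ty_{l,t}\Bigr\|_q\approx\Bigl\|\sum_la_l^2\sum_ty_{l,t}^2\Bigr\|_r^{1/2}.$$
Since $\|\sum a_l^2u_l\|_r\geqslant\max_la_l^2\cdot\inf_l\|u_l\|_r$, both errors are negligible if $\sum\eta_l$ is small enough.
\end{proof}

\begin{theorem}\label{criterion} Let $\nu$ be a finitely additive function from the clopen subsets of $\Delta$ into $\mathfrak C(X)$. Suppose there is $c>0$ such that for each clopen $B$ with $|B|\geqslant1/2$,
$$\sum_{I\in\D_m,\,I\subset B}\|\nu(I)\|_r^r\geqslant c$$
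for all sufficiently large $m$. Then $X$ contains an isomorph of $L_q$.
\end{theorem}

\begin{proof} For clopen $A$, let
$$\lambda(A)=\int\nu(A)\,\nu(\Delta)^{r-1},\qquad\mu(A)=\lim_m\sum_{I\in\D_m,\,I\subset A}\|\nu(I)\|_r^r.$$
Since $\nu$ takes non-negative values, these sums are non-increasing once $A$ is $\D_m$-measurable, and $\mu(I)\leqslant\|\nu(I)\|_r^r\leqslant\lambda(I)$ for $I\in\D$. Both $\lambda$ and $\mu$ extend to finite Borel measures on $\Delta$, and $\mu\leqslant\lambda$.

If $\mu$ were concentrated on a countable set, removing a small clopen neighborhood of finitely many points would leave a clopen $B$ with $|B|\geqslant1/2$ and $\mu(B)<c$. This contradicts the hypothesis. Therefore there are $c'>0$ and a Borel set $G$ such that $\lambda|_G$ is non-zero and non-atomic, and $\mu\geqslant c'\lambda$ on $G$.

For $\phi=\sum_{I\in\D_m}a_I1_I$, let $V\phi=\sum a_I\nu(I)$. By Jensen's inequality, $|V\phi|^r\leqslant\nu(\Delta)^{r-1}V(|\phi|^r)$, so $V$ extends to a contraction from $L_r(\lambda)$ into $L_r$. If $\phi\geqslant0$, then $V\phi\in\mathfrak C(X)$ and
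$$\|V\phi\|_r^r\geqslant\sum a_I^r\|\nu(I)\|_r^r\geqslant\int\phi^r\,d\mu.$$
By density, $V\phi\in\mathfrak C(X)$ and $\|V\phi\|_r^r\geqslant\int\phi^r\,d\mu$ for every non-negative $\phi\in L_r(\lambda)$. Let $(h_l)$ be a normalized Haar system in $L_q(G,\lambda)$ and let $u_l=V(h_l^2)$. Then $\|\sum a_l^2u_l\|_r^{1/2}$ is equivalent to $\|\sum a_l^2h_l^2\|_{L_r(\lambda)}^{1/2}$, and hence to $\|\sum a_lh_l\|_{L_q(\lambda)}$. Proposition \ref{squares} finishes the proof.
\end{proof}

\section{Rigidity of the embeddings}

In this section we prove Theorem \ref{threshold}$(i)$. Its last sentence follows from the displayed inequality, since $L_p$ embeds coarsely and uniformly into $L_q$ \cite{MN1}. For the inequality, after rescaling, it suffices to prove the following.

\begin{theorem}\label{rigid} Let $2<p\leqslant q<\infty$ and $p>4-4/q$. There is $\rho_0=\rho_0(p,q)$ with the following property. If $X$ is a subspace of $L_q$, and $f:L_p\to X$ satisfies $\omega_f(1)\leqslant1$ and $\rho:=\rho_f(K)\geqslant\rho_0$ for some $K\geqslant1$, then $X$ contains an isomorph of $L_q$.
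\end{theorem}

Fix such $X$, $f$, and $K$, and note that $\|f(x)-f(y)\|\leqslant1+\|x-y\|$. We will enlarge $\rho_0$ finitely many times. The constants implied by $\lesssim$ do not depend on $K$, or on the parameters which we now choose. For $n\in\nn$, let
$$k=\lceil K^2(4n)^{2/p}\rceil,\qquad s=n^{2/(q-2)}k^{-q/(q-2)}.$$
Then $s\leqslant1$, because $p\leqslant q$. Moreover, $(k/(sn))^{q-2}=k^{2q-2}n^{-q}$, which tends to $0$ as $n\to\infty$ because $p>4-4/q$. Fix $n$ so large that $k/s\leqslant n$. Then $k\leqslant n$ and $ks=(n/k)^{2/(q-2)}\geqslant1$. We record that
\begin{equation}\label{par} 1/k\leqslant s\leqslant1,\qquad k/s\leqslant n,\qquad k^{1/2}s^{1/2-1/q}=n^{1/q}.\end{equation}

Let $\Lambda=\{1,\ldots,k\}\times\D$. For $\theta\in\nn^k$ and $\ee\in\Sigma$, define
$$x_\theta(\ee)=\sum_{i=1}^k\sum_{I\in\D_{\theta_i}}\ee_{i,I}1_I\in L_p.$$
For a clopen set $A$, let $\Gamma(A)=\{(i,I):I\subset A\}$ and $D_A=D_{\Gamma(A)}$. For functions on $\Sigma$ with values in $L_q$, $\|\cdot\|$ denotes the norm of $L_q(\Sigma;L_q)$.

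\begin{lemma}\label{gtheta} There are functions $g_\theta:\Sigma\to X$, $\theta\in\nn^k$, each depending only on the signs which occur in $x_\theta$, such that
\begin{enumerate}[(i)]
\item $\|g_\theta-g_{\theta'}\|\lesssim1$ if $\theta$ and $\theta'$ differ in one entry,
\item $\|g_\theta\|\lesssim k^{1/2}$, and $\|g_\theta-T_tg_\theta\|\lesssim(kt)^{1/2}$ for $t\geqslant1/k$,
\item $\|D_Ag_\theta\|\gtrsim\rho$ if $A$ is $\D_{\min\theta}$-measurable and $|A|\geqslant1/4n$,
\item for each $d$, $g_\theta$ takes values in $X_d$ whenever $\min\theta$ is large enough.
\end{enumerate}
\end{lemma}

\begin{proof} Let $f_\theta=f\circ x_\theta-\E(f\circ x_\theta)$. We first verify $(i)$--$(iii)$ for $f_\theta$. Item $(i)$ holds because $\|x_\theta(\ee)-x_{\theta'}(\ee)\|_p\leqslant2$.

For $(ii)$, let $\ee'$ be obtained from $\ee$ as in the definition of $T_t$. At each point of $\Delta$, $x_\theta(\ee)-x_\theta(\ee')$ is a sum of $k$ independent, symmetric variables. Each is bounded by $2$ and is non-zero with probability at most $t_*=\min\{t,1\}$. Since $p\leqslant q$ and $kt_*\geqslant1$, Rosenthal's inequality gives $\E\|x_\theta(\ee)-x_\theta(\ee')\|_p^q\lesssim(kt_*)^{q/2}$. Hence $\|f_\theta-T_tf_\theta\|\lesssim(kt_*)^{1/2}$. Letting $t\to\infty$ gives the bound on $\|f_\theta\|$.

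For $(iii)$, let $\ee'$ be obtained by resampling the signs in $\Gamma(A)$, and let $Y=|A|^{-1}\int_A(x_\theta(\ee)-x_\theta(\ee'))^2$. At each point of $A$, the difference is a sum of $2k$ independent signs, so $\E Y=2k$ and $\E Y^2\leqslant3(2k)^2$. By the Paley--Zygmund inequality, $Y\geqslant k$ with probability at least $1/12$. In that event, $\|x_\theta(\ee)-x_\theta(\ee')\|_p\geqslant|A|^{1/p}k^{1/2}\geqslant K$. Since $f_\theta(\ee)-f_\theta(\ee')=D_Af_\theta(\ee)-D_Af_\theta(\ee')$, we obtain $2\|D_Af_\theta\|\geqslant12^{-1/q}\rho$.

We next claim that for each $d$, if $\min\theta$ is large enough, then
\begin{equation}\label{dist}\E\operatorname{dist}(f_\theta,X_d)^q\leqslant7^q.\end{equation}
Give the signs occurring in $x_\theta$ the Hamming metric $\sigma$ in which $(i,I)$ has weight $|I|$. If $\sigma(\ee,\ee')\leqslant(2k)^{-p}$, then $\|x_\theta(\ee)-x_\theta(\ee')\|_p^p\leqslant(2k)^{p-1}\cdot2\sigma(\ee,\ee')\leqslant1$. If $G$ is a set of probability at least $1/2$, then $\sigma(\cdot,G)$ vanishes on $G$ and has variance at most $\sum_i2^{-\theta_i}$. Hence $\E\sigma(\cdot,G)^2\leqslant2\sum_i2^{-\theta_i}$. Apply this to the sets on which $x^*(f_\theta)$ is at most, and at least, its median, where $x^*\in B_{X^*}$ is fixed. We find that $x^*(f_\theta)$ is within $1$ of its median with probability tending to $1$ as $\min\theta\to\infty$. It has mean zero and is bounded by $1+2k$, so $|x^*(f_\theta)|\leqslant3$ with probability tending to $1$. Since $X_d$ has finite codimension, there are finitely many $x_j^*\in B_{X^*}$ with $\operatorname{dist}(\cdot,X_d)\leqslant2\max_j|x_j^*(\cdot)|$. This proves \eqref{dist}.

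Choose $m_1<m_2<\ldots$ so that \eqref{dist} holds when $\min\theta\geqslant m_d$. If $m_d\leqslant\min\theta<m_{d+1}$, let $g_\theta(\ee)$ be the point of $X_d$ nearest to $f_\theta(\ee)$. If $\min\theta<m_1$, let $g_\theta=f_\theta$. Then $(iv)$ holds and $\|g_\theta-f_\theta\|\leqslant7$. So $(i)$--$(iii)$ pass to $g_\theta$, provided $\rho_0$ is large.
\end{proof}

The next proposition says that the influence of sets of measure about $1/n$ is retained at every finer resolution.

\begin{proposition}\label{fine} Let $B$ be clopen with $|B|\geqslant1/2$. If $m$ is large enough and $\min\theta\geqslant m$, then
$$\sum_{I\in\D_m,\,I\subset B}\|D_IT_sg_\theta\|^q\gtrsim\rho^qn.$$
\end{proposition}

\begin{proof} Write $g=g_\theta$. Take $m$ so large that $B$ is $\D_m$-measurable, and let $\mathcal I=\{I\in\D_m:I\subset B\}$. Give the members of $\mathcal I$ independent, uniformly distributed colors from $\{1,\ldots,n\}$, and let $A_j$ be the union of those of color $j$. If $m$ is large, each $A_j$ has measure at least $1/4n$ with probability at least $1/2$. So by Lemma \ref{gtheta}$(iii)$, with $\E$ denoting the average over colorings,
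\begin{equation}\label{low}\E\sum_j\|D_{A_j}g\|^q\gtrsim\rho^qn.\end{equation}

Let $t_l=2^{-l}s$, and let $l_0\geqslant0$ be maximal with $t_{l_0}\geqslant1/k$. Then
$$g-T_sg=(g-T_{t_{l_0}}g)+\sum_{l=1}^{l_0}T_{t_l}(g-T_{t_l}g).$$
The first term has norm $\lesssim1$. By Lemmas \ref{cube}$(i)$ and \ref{gtheta}$(ii)$ and by \eqref{par}, every coloring satisfies
$$\Bigl(\sum_j\|D_{A_j}(g-T_sg)\|^q\Bigr)^{1/q}\lesssim n^{1/q}+\sum_{l\geqslant1}t_l^{-1/q}(kt_l)^{1/2}\lesssim n^{1/q}.$$
Therefore, if $\rho_0$ is large, \eqref{low} also holds with $g$ replaced by $h=T_sg$.

Next, $h-E_\Lambda h=\sum_{l\geqslant0}T_{2^ls}(g-T_{2^ls}g)$. By Lemmas \ref{cube}$(ii)$ and \ref{gtheta}$(ii)$,
$$\Bigl\|\Bigl(\sum_{I\in\mathcal I}|D_Ih|^2\Bigr)^{1/2}\Bigr\|\lesssim\sum_{l\geqslant0}(2^ls)^{-1}(k2^ls)^{1/2}\lesssim(k/s)^{1/2}\leqslant n^{1/2}.$$
Since $\min\theta\geqslant m$, Lemma \ref{cube}$(iii)$ gives $\|D_{A_j}h\|\lesssim\|(\sum_{I\in\mathcal I,\,I\subset A_j}|D_Ih|^2)^{1/2}\|$. At each point of $\Sigma\times\Delta$, the inner sum is a sum of independent, non-negative functions of the coloring. Rosenthal's inequality yields
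$$\rho^qn\lesssim\E\sum_j\|D_{A_j}h\|^q\lesssim n^{1-q/2}\Bigl\|\Bigl(\sum_{I\in\mathcal I}|D_Ih|^2\Bigr)^{1/2}\Bigr\|^q+\sum_{I\in\mathcal I}\|D_Ih\|^q\lesssim n+\sum_{I\in\mathcal I}\|D_Ih\|^q.$$
Enlarging $\rho_0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}] Recall that $r=q/2$. For clopen $A$, let
$$\nu_\theta(A)=\sum_S|S\cap\Gamma(A)|\,e^{-s|S|}\,\widehat{g_\theta}(S)^2\in L_r.$$
Pointwise on $\Delta$,
\begin{equation}\label{nu}\E_\ee|D_AT_{s/2}g_\theta|^2\leqslant\nu_\theta(A)\leqslant s^{-1}\E_\ee g_\theta^2.\end{equation}
In particular, the $\nu_\theta(A)$ are bounded in the reflexive space $L_r$. Fix a free ultrafilter $\mathcal U$ on $\nn$ and define
$$\nu(A)=\lim_{\theta_1\to\mathcal U}\ldots\lim_{\theta_k\to\mathcal U}\nu_\theta(A),$$
the limits being weak limits. Since $\nu_\theta$ is additive on $\D_{\min\theta}$-measurable sets, $\nu$ is finitely additive. By Lemma \ref{gtheta}$(iv)$, $\nu$ takes values in $\mathfrak C(X)$. We will verify the hypothesis of Theorem \ref{criterion}.

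Fix $B$ and $m$ as in Proposition \ref{fine}. All sums below are over the $I\in\D_m$ contained in $B$. Let $\theta$ be random, with independent entries, each taking finitely many values, all at least $m$. The constants $c_1,c_2>0$ below may depend on $n$ and $k$, but not on $B$, $m$, or the law of $\theta$.

For $\omega\in\Delta$, let $\psi_I(\theta,\omega)$ be the norm in $L_q(\Sigma)$ of $\ee\mapsto(D_IT_sg_\theta)(\ee)(\omega)$. If $\theta$ and $\theta'$ differ in one entry, Lemmas \ref{cube}$(i)$ and \ref{gtheta}$(i)$ give
$$\sum_I\int|\psi_I(\theta,\omega)-\psi_I(\theta',\omega)|^q\,d\omega\leqslant\sum_I\|D_IT_s(g_\theta-g_{\theta'})\|^q\lesssim s^{-1}.$$
Apply Lemma \ref{hamming} to each $\psi_I(\cdot,\omega)$, then integrate in $\omega$ and sum in $I$. With Proposition \ref{fine}, we obtain
$$\rho^qn\lesssim k/s+C_k\sum_I\int(\E_\theta\psi_I^2)^{q/2}.$$
Since $k/s\leqslant n$, a last enlargement of $\rho_0$ yields
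\begin{equation}\label{c1}\Bigl(\sum_I\int(\E_\theta\psi_I^2)^{q/2}\Bigr)^{1/q}\geqslant c_1.\end{equation}

Let $\psi_I'$ be defined as $\psi_I$ was, with $s/2$ in place of $s$. By Fact \ref{classical}$(i)$, $\psi_I$ is at most the $L_{q_1}(\Sigma)$ norm of $D_IT_{s/2}g_\theta$, where $q_1=\max\{2,1+(q-1)e^{-s}\}<q$. By the inequalities of H\"older and Young and by \eqref{nu}, for each $\eta>0$ there is $C_\eta=C(\eta,q,s)$ such that
$$\psi_I\leqslant\eta\psi_I'+C_\eta\nu_\theta(I)^{1/2}.$$
Also $\sum_I\int(\psi_I')^q\lesssim s^{-1}k^{q/2}$ for each $\theta$, by Lemmas \ref{cube}$(i)$ and \ref{gtheta}$(ii)$. Choosing $\eta$ small and using the triangle inequality in \eqref{c1}, we find that
\begin{equation}\label{c2}\sum_I\|\E_\theta\nu_\theta(I)\|_r^r\geqslant c_2.\end{equation}

Finally, apply Mazur's theorem $k$ times to the finite tuple $(\nu_\theta(I))_I$, choosing first the law of $\theta_1$, then that of $\theta_2$, and so on. This shows that $(\nu(I))_I$ is a norm limit of tuples $(\E_\theta\nu_\theta(I))_I$ with $\theta$ as above. So \eqref{c2} gives $\sum_I\|\nu(I)\|_r^r\geqslant c_2$, and Theorem \ref{criterion} applies.
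\end{proof}

\section{An application}

We recall three results from the linear theory.

\begin{fact}\label{linear} Let $2<q<\infty$.
\begin{enumerate}[(i)]
\item \cite[Section 9]{JMST} Every subspace of $L_q$ isomorphic to $L_q$ contains a subspace which is isomorphic to $L_q$ and complemented in $L_q$.
\item \cite[Theorem 1.1]{BRS} Suppose that $L_q$ is isomorphic to a complemented subspace of a space with an unconditional Schauder decomposition $(W_n)$. Then either $L_q$ embeds linearly into some $W_n$, or some block sequence of $(W_n)$ is equivalent to the Haar basis of $L_q$.
\item \cite{LP} $L_q$ does not embed linearly into $\ell_q(\ell_2)$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{app}] $(i)$ By Theorem \ref{main} and Fact \ref{linear}$(i)$, $X$ contains a complemented copy of $L_p$. Now apply Pe\l czy\'nski's decomposition method.

$(ii)$ For a Banach space $Y$ and $j\in\nn$, let $\mathcal T_j(Y)$ be the tree, ordered by extension, of all linear maps $u:P_m(L_p)\to Y$, $m\geqslant0$, with $\|x\|/j\leqslant\|ux\|\leqslant\|x\|$. Then $Y$ contains $L_p$ linearly if and only if some $\mathcal T_j(Y)$ has an infinite branch. In \cite{BRS}, complemented subspaces $R_\alpha$, $\alpha<\omega_1$, of $L_p$ are constructed which do not contain $L_p$, and for which the supremum of the orders of the trees $\mathcal T_j(R_\alpha)$ is at least $\alpha$.

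Fix $\alpha$, and let $\A$ be the set of subspaces of $L_p$ which embed coarsely or uniformly into $R_\alpha$. Both kinds of embeddability are witnessed by maps on a countable dense set, so $\A$ is analytic in the Effros Borel structure. By Theorem \ref{main}, no member of $\A$ contains $L_p$. For each $j$, consider the pairs $(Y,u)$ with $Y\in\A$ and $u\in\mathcal T_j(Y)$, and let $(Y,u)\prec(Y,v)$ if $u$ properly extends $v$. This relation is analytic and well-founded, so it has countable rank by the Kunen--Martin theorem \cite[31.1]{Kechris}. Hence $R_\beta\in\A$ for only countably many $\beta$. The spaces $X_\alpha$ can now be chosen from among the $R_\beta$ by transfinite recursion.
\end{proof}

\section{Sharpness of the exponent}

We now prove Theorem \ref{threshold}$(ii)$. Assume $2<p<4-4/q$, which forces $p<q$. Call a Banach space \emph{small} if it is isometric to a subspace of $L_q$ and isomorphic to a subspace of $\ell_q(\ell_2)$. We will map each ball of $L_p$ into a small space, with moduli independent of the radius.

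\begin{lemma}\label{degree} Let $(\Omega_a)_{a\in\nn}$ be finite probability spaces and let $H$ be a separable Hilbert space. Let $W_d(H)$ be the closed span in $L_q(\prod\Omega_a;H)$ of the functions which depend on at most $d$ coordinates. Then $W_d(H)$ is small.
\end{lemma}

\begin{proof} The case $d=0$ is clear. For $G\in W_d(H)$, let $(G_a)$ be its martingale differences with respect to the coordinates, and let $\widetilde G(\zeta)=(G_a(\zeta_1,\ldots,\zeta_{a-1},\cdot))_a$. This function takes values in $H'=(\oplus_aL_2(\Omega_a;H))_{\ell_2}$ and belongs to $W_{d-1}(H')$. By Fact \ref{mart}$(i)$ and $(iii)$,
$$\|G\|_q^q\approx\|\E G\|^q+\sum_a\|G_a\|_q^q+\|\widetilde G\|_q^q.$$
Each $G_a$ is measurable with respect to a fixed finite $\sigma$-algebra. Thus $W_d(H)$ embeds into $\ell_q(H)\oplus W_{d-1}(H')$, and we conclude by induction.
\end{proof}

The next lemma maps a large ball of $L_p$ into a much smaller sphere of $L_q$.

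\begin{lemma}\label{poisson} For each $M\geqslant1$, there is a map $\psi_M$ from $L_p(\ell_2)$ into the sphere of radius $M^{1/q}$ of a separable space $L_q(\mathbb P;\mathbb R^2)$ such that, if $\|b\|,\|b'\|\leqslant t$,
$$\min\{M,\|b-b'\|^p\}\lesssim\|\psi_M(b)-\psi_M(b')\|^q\lesssim\|b-b'\|^p+M^{1-q/2}t^{(p-2)q/2}\|b-b'\|^q.$$
\end{lemma}

\begin{proof} It suffices to treat $b\in L_p$. Give $\Delta\times(0,\infty)\times[0,2\pi)$ the measure $\sigma=d\omega\,\xi^{-1-p}d\xi\,d\vartheta$. Let $\chi(y)=\min\{1,(2|y|-1)_+\}$ and
$$u_b(\omega,\xi,\vartheta)=\chi(\xi b(\omega))\sin(\xi b(\omega)+\vartheta).$$
The support of $u_b$ has finite measure. The function $u=u_b-u_{b'}$ satisfies $|u|\leqslant\min\{2,3\xi|b-b'|\}$, and it vanishes unless $\xi\max\{|b|,|b'|\}\geqslant1/2$. Integrating in $\xi$, and using $2<p<q$ and H\"older's inequality,
$$\|u\|_q^q\lesssim\|b-b'\|^p,\qquad\|u\|_2^2\lesssim\int|b-b'|^2\max\{|b|,|b'|\}^{p-2}\lesssim t^{p-2}\|b-b'\|^2.$$
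If $2\leqslant\xi|b(\omega)-b'(\omega)|\leqslant3$, then the complex numbers $\chi(\xi b)e^{i\xi b}$ and $\chi(\xi b')e^{i\xi b'}$ are at distance at least $1$. Indeed, one of them has modulus $1$ and their directions make an obtuse angle. So $|u|\geqslant1/2$ for at least half of all $\vartheta$. Hence $G=\{|u|\geqslant1/2\}$ satisfies $\sigma(G)\gtrsim\|b-b'\|^p$.

Let $\Pi$ be a Poisson process with intensity $\sigma/M$, let $Z_b=\sum_{v\in\Pi}u_b(v)$, and let $\psi_M(b)=M^{1/q}e^{iZ_b}$. Since adding $\pi$ to $\vartheta$ reverses the sign of $u$, $Z_b-Z_{b'}$ is a symmetric compound Poisson variable. Rosenthal's inequality gives
$$\E|Z_b-Z_{b'}|^q\lesssim M^{-1}\|u\|_q^q+(M^{-1}\|u\|_2^2)^{q/2},$$
which is the upper estimate. With probability $1-e^{-\sigma(G)/M}$, $\Pi$ meets $G$. In that event, conditionally on everything but the sign of one such jump, $Z_b-Z_{b'}$ takes two equally likely values $w\pm w'$ with $1/2\leqslant w'\leqslant2$. For one of them, $|e^{i(w\pm w')}-1|\geqslant\sin(1/2)$. This gives the lower estimate.
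\end{proof}

Since $p<4-4/q$, we have $q(p-2)/(q-2)<2$. So we may fix $\beta,\eta>0$ with
\begin{equation}\label{beta}(1+\eta)q(p-2)<\beta(q-2),\qquad\beta(1+\eta)^2<2.\end{equation}
Let $t_j=t_0^{(1+\eta)^j}$, where $t_0\geqslant64$ is so large that $t_{j+1}\geqslant2t_j$. Fix $L\in\nn$ with $(1+\eta)^{L-1}\geqslant p+1$. These choices depend only on $p$ and $q$.

\begin{proposition}\label{balls} There are a constant $C$ and a function $\kappa:[0,\infty)\to[0,\infty)$ with the following property. For each $R\geqslant1$, there are a small space $W$ and a map $F:RB_{L_p}\to W$ such that $\omega_F(1)\leqslant C$, and such that $\|F(x)-F(x')\|\leqslant D$ implies $\|x-x'\|\leqslant\kappa(D)$.
\end{proposition}

\begin{proof} We cut $x$ into blocks according to the norms of its tails. One part of $F$ will record the blocks separately, and another will record their conditional square function. No constant below depends on $R$ unless we say so.

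\emph{Tails.} Let $d_0=P_0x$ and $d_m=(P_m-P_{m-1})x$. Choose $J\geqslant2$ so that $\|(d_m)_m\|_{L_p(\ell_2)}\leqslant t_J$ for all $x\in RB_{L_p}$, and let $N=J+L$ and $Q=\lceil4R^2\rceil$. Define $y=(y_l)_{l\geqslant1}\in L_p(\ell_2)$ by listing $\lceil t_N^2\rceil$ copies of the function $1$, then $Q$ copies of $d_0/\sqrt Q$, then $Q$ copies of $d_1/\sqrt Q$, and so on. Then $y_l$ is $\D_l$-measurable and $\|y_l\|_p\leqslant1$.

Primes will denote the objects associated with a second point $x'$. Put $\delta=\|y-y'\|\approx\|x-x'\|$. Since the ball is convex, it suffices to bound $\|F(x)-F(x')\|$ from above when $\delta\leqslant1$. Let $\tau_l=\|(y_{l'})_{l'\geqslant l}\|$. Then
$$\tau_1\geqslant t_N,\qquad\tau_l\downarrow0,\qquad\tau_l-\tau_{l+1}\leqslant1,\qquad|\tau_l-\tau_l'|\leqslant\delta.$$
Note that the restriction of $y$ to $\{l:\tau_l\leqslant t\}$ has norm at most $t$.

\emph{Probability vectors.} Fix a Lipschitz function $0\leqslant\gamma\leqslant1$ which equals $1$ on $[5/8,7/8]$ and vanishes off $(1/2,1)$. For $0\leqslant i\leqslant N$, let $z=(\gamma(\tau_l/t_i)y_l/t_i)_l$. The properties of $(\tau_l)$ give $1/8\leqslant\|z\|\leqslant1$ and $\|z-z'\|\lesssim\delta/t_i$. Define a probability vector by
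$$\pi_i(l)=\|z\|^{-p}\int z_l^2|z|^{p-2}.$$
It is supported on $\{l:t_i/2<\tau_l<t_i\}$. The Mazur map $z\mapsto z|z|^{p/2-1}$ is Lipschitz from the ball of $L_p(\ell_2)$ into $L_2(\ell_2)$, so $\|\pi_i^{1/2}-(\pi_i')^{1/2}\|_2\lesssim\delta/t_i$. Therefore
\begin{equation}\label{clock}\|\pi_i-\pi_i'\|_1\lesssim\delta/t_i,\qquad\|\pi_i^{1/q}-(\pi_i')^{1/q}\|_q^q\lesssim(\delta/t_i)^2.\end{equation}

\emph{Blocks.} For $2\leqslant j\leqslant J$, let $\phi_j(\tau)$ equal $1$ at $t_j$, vanish off $(t_{j-1},t_{j+1})$, and be affine in $\log\tau$ on $[t_{j-1},t_j]$ and on $[t_j,t_{j+1}]$. Let $b_j=(\phi_j(\tau_l)y_l)_l$, $\delta_j=b_j-b_j'$, and $S=\|(\sum_j|\delta_j|^2)^{1/2}\|_p$. Then
\begin{equation}\label{blocks}\Bigl\|\Bigl(\sum_{j\leqslant i}|b_j|^2\Bigr)^{1/2}\Bigr\|_p\leqslant t_{i+1},\qquad\delta\leqslant2S+2t_2,\qquad S\lesssim1\text{ if }\delta\leqslant1.\end{equation}
The first inequality is clear. For the second, $y_l\neq y_l'$ implies $\tau_l,\tau_l'\leqslant t_J$. Moreover, $\sum_j\phi_j=1$ on $[t_2,t_J]$, and at most four of the $\delta_j$ are non-zero in any coordinate. For the third, write the $l^{th}$ coordinate of $\delta_j$ as
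$$\phi_j(\tau_l)(y_l-y_l')+(\phi_j(\tau_l)-\phi_j(\tau_l'))y_l'.$$
The first terms contribute at most $\delta$ to $S$. The second terms vanish if $\tau_l'<4$. If $2^a\leqslant\tau_l'<2^{a+1}$ with $a\geqslant2$, then $\sum_j|\phi_j(\tau_l)-\phi_j(\tau_l')|\lesssim2^{-a}/a$, while $y'$ has norm at most $2^{a+1}$ on these coordinates. By the triangle inequality in $L_{p/2}$, the second terms contribute $\lesssim(\sum_aa^{-2})^{1/2}$.

\emph{The first map.} Let $M_j=t_j^\beta$, $\psi_j=\psi_{M_j}(b_j)$, and
$$\Phi_j=(\pi_{j-2}(l)^{1/q}\psi_j)_l,\qquad\Phi=(\Phi_j)_{j=2}^J,$$
with $\ell_q$ norms in both indices. Since $\|\psi_j\|=\|\psi_j'\|=M_j^{1/q}$, the number $e_j=M_j^{1/q}\|\pi_{j-2}^{1/q}-(\pi'_{j-2})^{1/q}\|_q$ is at most $\|\Phi_j-\Phi_j'\|$. Also $\|\Phi_j-\Phi_j'\|$ and $\|\psi_j-\psi_j'\|$ differ by at most $e_j$. So Lemma \ref{poisson} gives
\begin{equation}\label{firstlow}\|\Phi-\Phi'\|^q\gtrsim\sum_j\min\{M_j,\|\delta_j\|^p\}.\end{equation}
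If $\delta\leqslant1$, then $\sum_j\|\delta_j\|^p\leqslant S^p\lesssim1$. By Lemma \ref{poisson}, \eqref{clock}, and \eqref{beta},
$$\|\Phi-\Phi'\|^q\lesssim\sum_j\Bigl(\|\delta_j\|^p+M_j^{1-q/2}t_{j+1}^{(p-2)q/2}+M_jt_{j-2}^{-2}\Bigr)\lesssim1.$$

If $\pi_{j-2}(l)>0$, then $b_j$ is supported on the coordinates before $l$. So it lies in a bounded subset of a finite dimensional space which does not depend on $x$. Then $\psi_j$ lies in a fixed compact set, and hence within $2^{-j}$ of the space $E_{j,l}$ of functions measurable with respect to a fixed finite $\sigma$-algebra. Therefore $\Phi$ is always within distance $1$ of the small space $(\oplus_{j,l}E_{j,l})_{\ell_q}$.

\emph{The second map.} For $0\leqslant i\leqslant N$ and $l\geqslant1$, take independent random variables $U_{i,l}$ and $w_{i,l}$. Here $U_{i,l}$ is uniform on the multiples of $(2^l\lceil t_i\rceil)^{-1}$ in $(0,1]$, and $w_{i,l}$ is uniform on $\{0,1\}^l$. We regard each pair $(U_{i,l},w_{i,l})$ as one coordinate of a product of finite probability spaces. Let
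$$\A=\{(i,l):U_{i,l}\leqslant(i+3)\pi_i(l)\},$$
and call $\{l:(i,l)\in\A\}$ the $i^{th}$ \emph{row}. The $i^{th}$ row is empty with probability at most $e^{-i-2}$. By \eqref{clock}, the $i^{th}$ rows of $\A$ and $\A'$ differ with probability
\begin{equation}\label{rows}\lesssim(i+3)(1+\delta)/t_i.\end{equation}

Put $m_{N+1}=0$ and $I_{N+1}=\Delta$. For $i=N,\ldots,0$, let $m_i$ be the least member of the $i^{th}$ row, or $m_{i+1}$ if that row is empty. Then $m_i\geqslant m_{i+1}$. Let $I_i\in\D_{m_i}$ be the subcylinder of $I_{i+1}$ whose digits in the positions $m_{i+1}+1,\ldots,m_i$ are those of $w_{i,m_i}$. Given the $U_{i,l}$, the $I_i$ are distributed as the cylinders of levels $m_i$ containing a random point of $\Delta$. In the Hilbert space $H=\ell_2(L_2(\ell_2))$, define the random vector
$$h=\bigl(|I_{j+L}|^{-1/2}1_{I_{j+L}}b_j\bigr)_{j=2}^J.$$

Condition on the $U_{i,l}$, and let $i^*$ be the largest index of a row in which $\A$ and $\A'$ differ, or $-1$ if there is none. For $j+L>i^*$, the vectors $h$ and $h'$ use the same cylinder. So for any set $E$ of such $j$,
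\begin{equation}\label{cond}\E_w\Bigl(\sum_{j\in E}\|h_j-h_j'\|^2\Bigr)^{p/2}=\Bigl\|\sum_{j\in E}P_{m_{j+L}}|\delta_j|^2\Bigr\|_{p/2}^{p/2}.\end{equation}
By Fact \ref{mart}$(iii)$, this is $\lesssim S^p$. In the same way, by \eqref{blocks}, the components with $j\leqslant i^*-L$, if there are any, contribute $\lesssim t_{i^*-L+1}^p\leqslant t_{i^*}^{p/(p+1)}$. So if $\delta\leqslant1$, then \eqref{rows} gives
$$\E\|h-h'\|^p\lesssim1+\sum_i(i+3)t_i^{-1/(p+1)}\lesssim1.$$

For arbitrary $\delta$, use \eqref{rows} to choose $2\leqslant j_0\lesssim\log(2+\delta)$ such that $t_{j_0-2}\geqslant\delta$ and such that $i^*\geqslant j_0$ with probability at most $1/4$. With probability at least $1/2$, we have $i^*<j_0$ and no row of $\A$ is empty. Assume this event. If $j\geqslant j_0$, then $\delta_j$ is supported on coordinates $l$ with
$$\tau_l>t_{j-1}-\delta\geqslant t_{j-2}>\tau_{m_{j-2}}.$$
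Hence $|\delta_j|^2$ is $\D_{m_{j-2}}$-measurable. Apply the second part of Fact \ref{mart}$(iii)$ to the functions $|\delta_j|^2$, $j\geqslant j_0$, along each residue class modulo $L+2$, in decreasing order of $j$. With \eqref{cond}, we obtain
\begin{equation}\label{secondlow}\Bigl\|\Bigl(\sum_{j\geqslant j_0}|\delta_j|^2\Bigr)^{1/2}\Bigr\|_p^p\lesssim\E\|h-h'\|^p+\sum_j\|\delta_j\|^p.\end{equation}

By Schoenberg's theorem (see \cite[Chapter 8]{BL}), there is $\Psi:H\to H$ with $\Psi(0)=0$ and $\|\Psi(u)-\Psi(v)\|=\|u-v\|^{p/q}$. Let $G=\Psi(h)$, so that $\|G-G'\|_q^q=\E\|h-h'\|^p$. We claim that for some $d$ depending on $R$, $G$ is always within distance $1$ of $W_d(H)$.

For a subset $E$ of the finite set $\{(i,l):\pi_i(l)>0\}$, let $G_E$ be the function obtained by using $E$ in place of $\A$. It depends only on the $w_a$, $a\in E$, and $\|G_E\|_q^q\lesssim t_{J+1}^p$. By M\"obius inversion,
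$$G=\sum_E1_{\{E\subset\A\}}\sum_{E'\subset E}(-1)^{|E\setminus E'|}G_{E'}.$$
The terms with $|E|\leqslant d$ lie in $W_d(H)$. Given $\A$, the sum of the remaining terms is zero if $|\A|\leqslant d$, and it has $L_q$ norm $\lesssim3^{|\A|}t_{J+1}^{p/q}$ in any case. Now $|\A|$ is a sum of independent indicators with mean at most $\sum_{i\leqslant N}(i+3)$. So $\E[3^{q|\A|}1_{\{|\A|>d\}}]\to0$ as $d\to\infty$, uniformly in $x$. This proves the claim.

\emph{Conclusion.} Let $W=(\oplus_{j,l}E_{j,l})_{\ell_q}\oplus_qW_d(H)$, which is small by Lemma \ref{degree}. Let $F(x)$ be a point of $W$ within distance $2$ of $(\Phi,G)$. We have shown that $\omega_F(1)\lesssim1$.

Suppose $\|F(x)-F(x')\|\leqslant D$, and let $C_D$ denote constants depending only on $D$, $p$, and $q$. By \eqref{firstlow}, the indices $j$ with $M_j<\|\delta_j\|^p$ satisfy $M_j\leqslant C_D$. For these, $j\leqslant C_D$ and $\|\delta_j\|\leqslant2t_{j+1}\leqslant C_D$. Hence $\sum_j\|\delta_j\|^p\leqslant C_D$. Using \eqref{secondlow} for $j\geqslant j_0$ and the triangle inequality for $j<j_0$, we get $S\leqslant C_Dj_0$. By \eqref{blocks}, $\delta\leqslant C_D\log(2+\delta)$, which bounds $\delta$ in terms of $D$.
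\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}$(ii)$] For $n\geqslant1$, let $F_n:2^{n+2}B_{L_p}\to W^{(n)}$ be given by Proposition \ref{balls}, translated so that $F_n(0)=0$. Then $\|F_n(x)\|\lesssim2^n$. Let $\chi_n$ equal $1$ on $[2^{n-1},2^{n+1}]$, vanish off $(2^{n-2},2^{n+2})$, and be affine on the two remaining intervals. Define
$$f:L_p\to X=\mathbb R\oplus_q\Bigl(\oplus_nW^{(n)}\Bigr)_{\ell_q},\qquad f(x)=\bigl(\|x\|,(\chi_n(\|x\|)F_n(x))_n\bigr).$$
At most four of the $\chi_n$ are non-zero at any point, and $\chi_n$ is $2^{2-n}$-Lipschitz. So $\omega_f(1)<\infty$.

Suppose $\|f(x)-f(x')\|\leqslant D$ and $\|x'\|\leqslant\|x\|$, so that $\|x\|-\|x'\|\leqslant D$. If $\|x\|\leqslant2D+2$, then $\|x-x'\|\leqslant4D+4$. Otherwise $\|x\|$ and $\|x'\|$ lie in a common interval $[2^{n-1},2^{n+1}]$, and $\|x-x'\|\leqslant\kappa(D)$. Thus $f$ is a coarse embedding.

The space $X$ is isometric to a subspace of $L_q$. If it contained $L_q$, it would contain a complemented copy by Fact \ref{linear}$(i)$. Every normalized block sequence of an $\ell_q$-sum is equivalent to the $\ell_q$ basis. So by Fact \ref{linear}$(ii)$, $L_q$ would embed into some $W^{(n)}$, and hence into $\ell_q(\ell_2)$. This contradicts Fact \ref{linear}$(iii)$.
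\end{proof}

\begin{question} Suppose $p=4-4/q>2$. If $L_p$ coarsely embeds into a subspace $X$ of $L_q$, must $X$ contain an isomorph of $L_q$?
\end{question}

\end{document}
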